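\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\vac}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\git}{/\!\!/}
\newcommand{\ee}[1]{e^{#1\pi\sqrt{-1}\,}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Span}{Span}

\title{The irreducible weak modules for the fixed point subalgebra of a $C_2$-cofinite vertex operator algebra by a reductive group}
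\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type and $G$ a reductive group of automorphisms whose Lie algebra $\fg$ acts by zero modes of weight one vectors. This covers every reductive group of automorphisms of a positive definite lattice vertex operator algebra. We show that every irreducible weak $V^G$-module is a subquotient of a module constructed from two pieces of data: an irregular $G$-connection on the formal punctured disc, and an $\N$-graded twisted module for the fixed point subalgebra of a Levi subgroup. We also show that the associated variety of $V^G$ has normalization $\fg\git G$ and that the normalization map is bijective.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Let $V$ be a vertex algebra, $G$ a group of automorphisms of $V$, and $V^G$ the fixed point subalgebra. When $G$ is finite, one expects each irreducible $V^G$-module to occur in a $g$-twisted $V$-module for some $g\in G$. Tanabe \cite{T1,T2} established this for all weak modules, with no grading assumed, when $V=V_L$ is the vertex algebra of a non-degenerate even lattice and $G=\langle\theta\rangle$ has order $2$.

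His proof passes through the representations of $M(1)^+$. This algebra is also a fixed point subalgebra of $V_L$, but for an infinite group, namely a torus extended by $\theta$. The Virasoro algebra of central charge $1$ and the simply laced principal $W$-algebras of central charge equal to the rank arise in the same way. For such groups the irreducible weak modules are not accounted for by the elements of $G$. In this paper we show that the missing parameters are irregular connections.

We make the following assumption throughout.
\begin{quote}
(A) $V$ is a simple $C_2$-cofinite vertex operator algebra of CFT type. The group $G$ is a reductive algebraic group of automorphisms of $V$, not necessarily connected. Its Lie algebra $\fg$ is identified with a $G$-stable subalgebra of $V_1$, and $h\in\fg$ acts on $V$ as the mode $h_0$.
\end{quote}
By \cite{DN1}, (A) holds for every reductive group of automorphisms of $V_L$ when $L$ is positive definite.

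Let $k\supset\C$ be an algebraically closed field and $V_k=V\otimes k$. A \emph{twisting datum} over $k$ is a pair $(q,g)$, where
\[
q=\sum_{i=1}^m h^iz^{-r_i}\qquad(m\ge0,\ r_i\in\Q,\ r_1>\dots>r_m>0)
\]
has commuting semisimple coefficients $h^i\in\fg\otimes k$, and $g\in G(k)$ satisfies $gh^i=e^{-2\pi\sqrt{-1}\,r_i}h^i$ for all $i$. This is the normal form for the irregular part of a $G$-connection on the formal punctured disc \cite{BV}. Let $G_q$ be the centralizer of $h^1,\dots,h^m$. The element $g$ normalizes $G_q$, and a power of $g$ lies in $G_q$. For a weak $g$-twisted $V_k^{G_q}$-module $N$, we define another such module $N^q$ on the same space by
\begin{equation}\label{eq:twist}
Y_{N^q}(a,z)=Y_N(\Delta_q(z)a,z),\qquad
\Delta_q(z)=\exp\Big(\sum_{i=1}^m\sum_{j\ge1}\binom{-r_i}{j}z^{-r_i-j}(h^i)_j\Big).
\end{equation}
By restriction, $N^q$ is an untwisted weak $V^G$-module. Here is the main result.

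\begin{theorem}\label{thm:main}
Assume {\rm(A)} and let $M$ be an irreducible weak $V^G$-module. There exist
\begin{enumerate}
\item an algebraically closed field $k$ of finite transcendence degree over $\C$,
\item a twisting datum $(q,g)$ over $k$, and
\item a $\frac1T\N$-graded weak $g$-twisted $V_k^{G_q}$-module $N$, for some $T\in\Z_{>0}$,
\end{enumerate}
such that $M$ is isomorphic to a subquotient of $N^q$.
\end{theorem}

The first step of the proof determines the associated variety $X_{V^G}$, which is the variety of characters of $R_{V^G}=V^G/C_2(V^G)$. For $h\in\fg$ and $a\in V$, let $x_h(a)\vac$ be the weight zero component of $e^{h_1}a$.

\begin{theorem}\label{thm:variety}
Assume {\rm(A)}. The algebra $R_{V^G}$ is finitely generated, and $h\mapsto x_h$ induces a finite bijective morphism $\fg\git G\to X_{V^G}$.
\end{theorem}

\begin{corollary}\label{cor}
If $\dim G>0$, then $V^G$ has uncountably many irreducible weak modules that admit no $\N$-grading.
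\end{corollary}

Theorem \ref{thm:main} reduces the search for irreducible weak modules to graded modules, which are controlled by twisted Zhu algebras \cite{DLM2}. It does not classify those graded modules, and it does not cover indefinite lattices. For $V^G=M(1)^+$, the algebra $V^{G_q}$ is $M(1)^+$ if $q=0$ and $M(1)$ otherwise, and the graded irreducible $M(1)^+$-modules are listed in \cite{DN2}. The field $k$ cannot be avoided. Indeed, $M(1)$ has irreducible weak modules on which a lowering operator has no eigenvector, whereas for $k=\C$ such an operator acts locally finitely on $N^q$.

For finite $G$, Theorem \ref{thm:variety} says that $V^G$ is $C_2$-cofinite. This is due to Miyamoto \cite{M} for solvable groups and to Riesen \cite{R} in general; see also \cite{CM,DRX}. For $\dim G>0$, the results on ungraded modules that we know of concern particular algebras. Mazorchuk and Zhao \cite{MZ} described the irreducible weak modules for the Virasoro algebra. Whittaker modules for $M(1)^+$ and for finite orbifolds are treated in \cite{T3,ALPY}. Feigin and Lentner \cite{FL} studied modules twisted by irregular connections in the case of symplectic fermions.

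The shape of Theorem \ref{thm:main} is modelled on the Hukuhara--Turrittin--Levelt theorem \cite{BV} and on Yu's construction of representations of $p$-adic groups from depth zero representations of twisted Levi subgroups \cite{Y}. The operator \eqref{eq:twist} is a variant of Li's \cite{L2}. The use of Weyl's polarization theorem in Lemma \ref{l:fg} follows Linshaw \cite{Lin}. The reduction in Lemma \ref{l:uniform} is the usual one for $C_1$-cofinite modules \cite{H}.

We outline the proof of Theorem \ref{thm:variety}. A point $x\in X_{V^G}$ extends to an invariant functional on $V$. Cramer's rule shows that its correlation functions satisfy differential equations with constant coefficients, so they are sums of exponentials times rational functions. The exponents define a semisimple element $h\in\fg$. After the exponentials are removed, $C_2$-cofiniteness forces $x=x_h$. The same argument shows that $V^G$ and $V^{G_h}$ have the same completion at $x_h$, where $G_h$ is the centralizer of $h$ (Proposition \ref{p:etale}).

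Theorem \ref{thm:main} then follows by induction. The most singular modes acting on a weak module commute, and after an extension of scalars they give a point $x_h$. By continuity the module extends from $V^G$ to $V^{G_h}$. There we can twist by $h$ and lower the order of the singularity.

Section \ref{s:pre} fixes notation. Section \ref{s:ode} contains the differential equations and their consequences. We prove Theorem \ref{thm:variety} in Section \ref{s:var}, and Theorem \ref{thm:main} and Corollary \ref{cor} in Section \ref{s:weak}.

\section{Preliminary}\label{s:pre}

Our general reference is \cite{LL}. We write $Y(a,z)=\sum_na_nz^{-n-1}$ and denote the conformal vector by $\omega$.

Let $g$ be an automorphism of finite order of a vertex operator algebra $U$, and $N$ a weak $g$-twisted $U$-module. If $ga=e^{2\pi\sqrt{-1}\,\rho}a$, the modes of $a$ on $N$ are the $a_l$ with $l\in\rho+\Z$. The twisted Jacobi identity states that, for such $l$, all $n\in\Z$ and all $v\in U$,
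\begin{equation}\label{eq:jacobi}
\sum_{i\ge0}\binom liw^{l-i}Y_N(a_{n+i}v,w)
=\sum_{i\ge0}(-1)^i\binom ni\Big(w^ia_{l+n-i}Y_N(v,w)-(-1)^nw^{n-i}Y_N(v,w)a_{l+i}\Big).
\end{equation}

On $V_k^{G_q}$ we have $(h^i)_0=0$, and hence $\Delta_q(z)Y(a,y)=Y(\Delta_q(z+y)a,y)\Delta_q(z)$. As in \cite{L2}, it follows that \eqref{eq:twist} satisfies the module axioms. The condition $gh^i=e^{-2\pi\sqrt{-1}\,r_i}h^i$ ensures that $N^q$ is again $g$-twisted. For $h\in V_1$ the commutator formula gives
\begin{equation}\label{eq:eh}
e^{h_1}Y(a,s)=Y(e^{sh_0}e^{h_1}a,s)\,e^{h_1}.
\end{equation}
Thus $e^{h_1}$ is a vertex algebra automorphism of $\ker h_0$. It follows that $x_h=x_0\circ e^{h_1}$ is a character of $R_U$ for every vertex operator subalgebra $U\subset\ker h_0$.

For a finite dimensional $G$-module $R$ we set $V[R]=(V\otimes R)^G$. Products of elements of $V[R]$ and $V[R']$ are taken in $V[R\otimes R']$. Every element of $V$ is a component of an element of some $V[R]$.

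\begin{lemma}\label{l:unit}
For each $R$ there are finitely many homogeneous $a^\alpha\in V[R]$, $b^\alpha\in V[R^*]$ and $n_\alpha\in\Z$ such that $\sum_\alpha(a^\alpha)_{n_\alpha}b^\alpha=\vac\otimes\id_R$.
\end{lemma}
\begin{proof}
We may assume that $R$ is irreducible. Every irreducible $G$-module occurs in $V$, by \cite{DLM1} applied to a maximal compact subgroup. So there is a homogeneous $0\ne b\in V[R^*]$, and its components are linearly independent. Since $V$ is simple, the Jacobson density theorem and \cite[Proposition 4.5.7]{LL} give $a^\alpha\in V\otimes R$ with $\sum(a^\alpha)_{n_\alpha}b=\vac\otimes\id_R$. Now replace each $a^\alpha$ by its invariant part.
\end{proof}

For $c^1,\dots,c^m\in V$, the series $Y(c^1,s_1)\cdots Y(c^m,s_m)\vac$ is the expansion of an element
\[
c^1(s_1)\cdots c^m(s_m)\in V[[s_1,\dots,s_m]][(s_i-s_j)^{-1}\mid i\neq j],
\]
which does not depend on the order of the factors. Its expansion in powers of $s_1-s_2$ is obtained by replacing $c^1(s_1)c^2(s_2)$ with $(Y(c^1,s_1-s_2)c^2)(s_2)$. The images of these elements under $\psi\in V^*$ are the \emph{correlation functions} of $\psi$. To \emph{clear denominators} is to multiply by powers of the $s_i-s_j$ so as to obtain a power series.

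Let $U$ be a vertex operator algebra of CFT type, $x\in X_U$, and $W$ a weak $U$-module. For $a\in U$, give the operator $a_{-1}-x(a)$ degree $1$ and the operator $a_{-j}$ degree $j$ for $j\ge2$. Let $F^eW$ be the sum of the images of all products of these operators of total degree at least $e$. In particular $F^eW=W$ for $e\le0$. The commutator formula and induction on the length of the product give
\begin{equation}\label{eq:filt}
a_nF^eW\subset F^{e-n-1}W\qquad(a\in U,\ n\in\Z).
\end{equation}
A linear map on $W$ is \emph{$x$-continuous} if it vanishes on some $F^eW$. By \eqref{eq:filt}, composition with a mode of $U$ preserves $x$-continuity. An $x$-continuous functional is a generalized eigenvector for the transpose of $a_{-1}$, with eigenvalue $x(a)$. Hence non-zero functionals that are continuous at distinct points are linearly independent.

Suppose that $R_U$ is finitely generated, or equivalently that $U$ is strongly finitely generated. Then $U/F^eU$ is finite dimensional. Moreover, a functional on $U$ is $x_0$-continuous if and only if it lies in the graded dual $U'$.

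Finally, we recall \cite[Proposition 8]{GN}. If a finite set of homogeneous vectors spans $V$ modulo $C_2(V)$, then $V$ is spanned by the vectors
\begin{equation}\label{eq:GN}
c^1_{-j_1}\cdots c^m_{-j_m}\vac\qquad(j_1>\dots>j_m>0),
\end{equation}
with the $c^i$ in that set.

\section{Differential equations for correlation functions}\label{s:ode}

In this section and the next, $U=V^G$. The quotient $\bar V=V/\Span\{u_{-2}v\mid u\in U,\ v\in V\}$ is an $R_U$-module, with $u$ acting as $u_{-1}$. For $x\in X_U$, let $\cN_e$ be the space of functionals on $V$ that vanish on $F^eV$.

\begin{lemma}\label{l:cramer}
Let $c^0\in V[R]$ and $c^1,\dots,c^m\in V$ be homogeneous, and let $H(s)$ be obtained from $c^0(s_0)\cdots c^m(s_m)$ by clearing denominators.
\begin{enumerate}
\item There is a monic polynomial $Q$ with coefficients in $R_U$ such that $Q(\partial_{s_0})H=0$ in $\bar V[[s]]\otimes R$.
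\item For $x\in X_U$ and $e\ge0$, there is a non-zero $Q\in\C[t]$ such that $Q(\partial_{s_0})\psi(H)=0$ for all $\psi\in\cN_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=\dim R$. Take homogeneous $a^1,\dots,a^n\in V[R]$ and $b^1,\dots,b^n\in V[R^*]$. In
\[
a^1(y_1)\cdots a^n(y_n)\,b^1(y_{n+1})\cdots b^n(y_{2n})
\]
clear denominators and contract the tensor factors by the invariant $\det(\langle v_i,v_j^*\rangle)$. Call the result $K(y)=\sum_\mu K_\mu y^\mu\in U[[y]]$.

We can choose the $a^i$ and $b^i$ so that some $K_\mu$ is a non-zero multiple of $\vac$. To see this, let each pair $(a^i,b^i)$ run through the pairs in Lemma \ref{l:unit}, and take the corresponding residues at $y_i=y_{n+i}$ of the contracted series. The sum of these residues is $n!\,\vac$.

Now form the product of all the $c^i(s_i)$, $a^i(y_i)$ and $b^i(y_{n+i})$. Clear denominators, using the same factors as in $H$ and $K$ together with powers of the $y_i-s_j$. Cramer's rule is the identity
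\[
v\det(\langle v_i,v^*_j\rangle)=\sum_{l=1}^nv_l\det(\langle v_i,v_j^*\rangle)\big|_{v_l\to v}
\]
of multilinear maps with values in $R$. Applying its terms to our series gives $\mathbf H=\sum_l\mathbf H_l$. In $\mathbf H$ the factors $a^i,b^i$ are contracted to an invariant. In $\mathbf H_l$ the factors $c^0$, $a^i$ $(i\ne l)$ and $b^i$ are contracted to an invariant.

Shift all the $y_i$ by a variable $t$. By associativity,
\begin{equation}\label{eq:shift}
\mathbf H(s,y+t)=\Pi(t)\,Y(K(y),t)H(s),
\end{equation}
where $\Pi(t)$ is a product of factors $t+y_i-s_j$, monic in $t$ of some degree $N_0$. The coefficients of $K$ lie in $U$. So in $\bar V$ the series \eqref{eq:shift} is a polynomial in $t$ of degree at most $N_0$, and the coefficient of $t^{N_0}$ is $K(y)H(s)$.

In the same way, $\mathbf H_l$ is a polynomial of bounded degree under the shift of $s_0$ and of all $y_i$ with $i\neq l$. Put $\Theta=\sum_i\partial_{y_i}$. For large $N$ we obtain
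\begin{equation}\label{eq:pde}
\prod_{l=1}^n(\partial_{s_0}-\partial_{y_l}+\Theta)^N\,\mathbf H=0
\end{equation}
in $\bar V$. On \eqref{eq:shift} the operator $\Theta$ acts as $\partial_t$, so it lowers the degree in $t$. The coefficient of $t^{N_0}$ in \eqref{eq:pde} is therefore
\begin{equation}\label{eq:pde2}
\prod_{l=1}^n(\partial_{s_0}-\partial_{y_l})^N\,\big(K(y)H(s)\big)=0.
\end{equation}
The coefficient of $y^\mu$ in \eqref{eq:pde2} is a differential equation for $H$ with leading term $K_\mu\partial_{s_0}^{nN}H$. This proves (1).

We prove (2) by induction on $e$, starting from $\cN_0=0$. Let $Q$ be a polynomial for $\cN_{e-1}$, and let $\psi\in\cN_e$. Since $\psi$ kills $u_{-j}V$ for $u\in U$ and $j>e$, equation \eqref{eq:pde} holds for $\psi(\mathbf H)$ with a larger $N$.

For $u\in U$ and $j\ge2$, the functionals $\psi\circ(u_{-1}-x(u))$ and $\psi\circ u_{-j}$ lie in $\cN_{e-1}$. Apply $\psi$ to \eqref{eq:shift} and consider the coefficients of $t^i$ with $i\ge N_0$. Apart from the term $x(K(y))\psi(H)t^{N_0}$, they consist of series $\psi'(H)$ with $\psi'\in\cN_{e-1}$, multiplied by polynomials of degree at most $N_0$ in $s_0$. These are killed by $Q(\partial_{s_0})^{N_0+1}$. Hence \eqref{eq:pde2} holds with $x(K)$ in place of $K$ and $Q(\partial_{s_0})^{N_0+1}\psi(H)$ in place of $H$. We conclude as in (1).
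\end{proof}

\begin{lemma}\label{l:fg}
The algebra $R_U$ is finitely generated. For each $R$, the module $V[R]$ is spanned by a finite dimensional subspace together with the vectors $u_{-1}c$, where $u\in\bigoplus_{n>0}U_n$ and $c\in V[R]$.
\end{lemma}
\begin{proof}
Let $E\subset\bigoplus_{n>0}V_n$ be a finite dimensional graded $G$-stable subspace that strongly generates $V$. Filter $V$ by giving $c^1_{-j_1}\cdots c^m_{-j_m}\vac$, with $c^i\in E$, the degree $\sum\wt c^i$. The associated graded algebra for the $(-1)$-product is commutative, and it is a $G$-equivariant quotient of $S=\operatorname{Sym}(E\otimes\C[t])$ \cite{L3}.

Apply Hilbert's finiteness theorem and Weyl's polarization theorem \cite[Theorem 2.5.A]{W} to copies of $E^*\oplus R^*$. We find $m_0$ such that the algebra $S^G$ and the $S^G$-module $(S\otimes R)^G$ are generated in polynomial degree at most $m_0$. Since $G$ is reductive, induction on the filtration shows the following. The algebra $R_U$, and the $R_U$-module $(\bar V\otimes R)^G$, are generated by the invariant linear combinations of monomials with at most $m_0$ factors.

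These combinations lie in the span of the coefficients of finitely many power series. Each of these series is obtained from a product of at most $m_0$ homogeneous components of the canonical element of $V[E^*]$, by clearing denominators and contracting. Apply Lemma \ref{l:cramer}(1) in each variable of each series. All the coefficients then lie in a finitely generated module over the subalgebra of $R_U$ generated by the coefficients of finitely many polynomials $Q$. So $R_U$ is finitely generated and $(\bar V\otimes R)^G$ is a finite $R_U$-module. This gives both assertions.
\end{proof}

For $m\geq1$ we put
\[
\cE_m=\bigoplus_{\lambda\in\C^m}e^{\lambda_1s_1+\dots+\lambda_ms_m}\,\C[s_i,(s_i-s_j)^{-1}].
\]
By Lemma \ref{l:cramer}(2), applied in each variable, the correlation functions of an $x$-continuous functional on $V$ lie in $\cE_m$. For invariant functionals we also have a uniform bound.

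\begin{lemma}\label{l:uniform}
Let $\psi\in V^*$ be $G$-invariant and $x$-continuous. For each $R$ there are a finite set $\Lambda\subset\C$ and $d\in\Z$ such that
\[
\psi(Y(c,s)v)\in\sum_{\lambda\in\Lambda}e^{\lambda s}s^d\,\C[s^{-1}]\otimes R\qquad\text{for all }c\in V[R],\ v\in V.
\]
\end{lemma}
\begin{proof}
By invariance it suffices to take $v\in V[R^*]$ and contract. Suppose $\psi\in\cN_{e_0}$. The space $\cN_{e_0}^G=(U/F^{e_0}U)^*$ is finite dimensional. So we can choose $\Lambda$ and $d_0$ that work for all functionals in $\cN_{e_0}^G$ when $c$ and $v$ lie in the finite dimensional subspaces of Lemma \ref{l:fg}.

We claim that $\Lambda$ and $d_0+e$ work for all $c,v$ and all $\psi\in\cN_e^G$ with $e\le e_0$. For $u\in U$ we have
\begin{align*}
Y(u_{-1}c,s)v&=\sum_{j\ge0}\big(s^ju_{-1-j}Y(c,s)v+s^{-1-j}Y(c,s)u_jv\big),\\
Y(c,s)u_{-1}v&=u_{-1}Y(c,s)v-\sum_{j\ge0}(-1)^js^{-1-j}Y(u_jc,s)v.
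\end{align*}
Here $\psi\circ(u_{-1}-x(u))\in\cN_{e-1}^G$ and $\psi\circ u_{-1-j}\in\cN^G_{e-1-j}$ for $j\ge1$. If $\wt u>0$, each pair of vectors on the right has smaller total weight than the pair on the left. The claim follows by induction on the total weight.
\end{proof}

\section{The associated variety of $V^G$}\label{s:var}

Let $D_i$ be the derivation of $\cE_m$ that multiplies the summand indexed by $\lambda$ by $\lambda_i$. The $D_i$ commute. The coefficients of the expansion of an element of $\cE_m$ in powers of $s_1-s_2$ lie in $\cE_{m-1}$, and
\begin{equation}\label{eq:D}
\text{this expansion carries }D_1+D_2\text{ to }D_2\text{ and commutes with }D_j\text{ for }j>2.
\end{equation}
Let $\cW$ be the space of $\psi\in V^*$ whose correlation functions lie in the $\cE_m$ and satisfy $D_1\psi(u(s_1)\cdots)=0$ for $u\in U$. Every $x$-continuous functional belongs to $\cW$, because after clearing denominators $\psi(u(s_1)\cdots)$ is a polynomial in $s_1$.

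Fix a basis $\{e^i\}$ of $\fg$ with dual basis $\{\xi_i\}$.

\begin{lemma}\label{l:A}
For $\psi\in\cW$ there are unique $\xi_i\cdot\psi\in\cW$ such that, for all $c^1,\dots,c^m\in V$,
\begin{equation}\label{eq:A}
D_1\psi\big(c^1(s_1)\cdots c^m(s_m)\big)=\sum_i(\xi_i\cdot\psi)\big((e^i_0c^1)(s_1)\,c^2(s_2)\cdots c^m(s_m)\big).
\end{equation}
These operators make $\cW$ a $G$-equivariant $\C[\fg]$-module.
\end{lemma}
\begin{proof}
We write $\Xi$ for an arbitrary product $c^2(s_2)\cdots c^m(s_m)$. We first note a cancellation rule. Let $\beta\in\End(R)\otimes V^*$, with $\End(R)$ acting on the factor $R$ of $V[R]$. If $\beta(c(s_1)\Xi)=0$ for all $c\in V[R]$ and all $\Xi$, then $\beta=0$. Indeed, take $c=a^\alpha$, include $b^\alpha$ in $\Xi$, and take the residue given by Lemma \ref{l:unit}. This rule gives the uniqueness.

For existence, fix $R$ and put
\begin{equation}\label{eq:beta}
\beta_R(\Xi)=\sum_\alpha\Res_{s=s'}(s-s')^{n_\alpha}D_s\,\psi\big(a^\alpha(s)b^\alpha(s')\Xi\big).
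\end{equation}
This is an $\End(R)$-valued function of $s'$ and the variables of $\Xi$. For $c\in V[R]$, consider
\[
f=\sum_\alpha(s-s')^{n_\alpha}\psi\big(a^\alpha(s)\,\langle b^\alpha(s'),c(s_1)\rangle\,\Xi\big).
\]
By Lemma \ref{l:unit}, $\Res_{s=s'}f=\psi(c(s_1)\Xi)$. This does not depend on $s'$, so \eqref{eq:D} gives $\Res_{s=s'}(D_s+D_{s'})f=0$. The expansion of $\langle b^\alpha(s'),c(s_1)\rangle$ has coefficients in $U$, so \eqref{eq:D} also gives $(D_{s'}+D_1)f=0$. Therefore
\begin{equation}\label{eq:A2}
D_1\psi(c(s_1)\Xi)=\Res_{s=s'}D_1f=\Res_{s=s'}D_sf=\beta_R(c(s_1)\Xi).
\end{equation}

The left side of \eqref{eq:A2} does not depend on $s'$. Taking the same residue as in the cancellation rule, we see that no $\beta_R(\Xi)$ depends on $s'$. The functions $\beta_R(\Xi)$ are compatible with expansion along the diagonals and with differentiation. Hence they are the correlation functions of the element of $\End(R)\otimes\cW$ given by $v\mapsto\beta_R(v(s_2))|_{s_2=0}$, which we also call $\beta_R$.

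By \eqref{eq:A2} and the cancellation rule, $\beta_R$ is natural in $R$. By \eqref{eq:D} and the cancellation rule applied twice, $\beta_{R\otimes R'}=\beta_R\otimes1+1\otimes\beta_{R'}$. By Tannaka duality, for each $v$ the family $(-\beta_R(v))_R$ is the action of an element $\sum_i(\xi_i\cdot\psi)(v)e^i$ of $\fg$. On $V[R]$, the actions of $\fg$ through $V$ and through $R$ differ by a sign. So \eqref{eq:A2} is \eqref{eq:A}.

The operators $\xi_i$ commute because $D_1D_2=D_2D_1$, again by cancellation. Equivariance follows from uniqueness.
\end{proof}

Let $h\in\fg$ be semisimple, with centralizer $G_h$ and orbit $O$. The pair $(V,G_h)$ also satisfies (A). We identify functionals on $V^{G_h}$ with $G_h$-invariant functionals on $V$, and similarly for $G$. For a $G_h$-invariant $\chi\in V^*$ and $f\in\C[O]$, put
\[
\chi^f(v)=\int_Gf(gh)\,\chi(g^{-1}v)\,dg,
\]
where the integral is the Reynolds operator of $\C[G]$. We have $(V\otimes\C[O])^G\cong V^{G_h}$. So every $G$-invariant functional on $V\otimes\C[O]$ has the form $v\otimes f\mapsto\chi^f(v)$ for a unique $\chi$.

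The coefficients of a given product $c^1(s_1)\cdots c^m(s_m)$ lie in finitely many isotypic components of $V$. On finitely many isotypic components, and for finitely many $f$, the integral can be replaced by a finite linear combination of evaluations at elements of $G$. Conversely, the pairing $\int_Gf(gh)f'(gh)\,dg$ on $\C[O]$ is non-degenerate. Hence there is an $f$ such that $\chi^f=\chi$ and $\chi^{\xi_if}=\xi_i(h)\chi$ on those components. Applying these two remarks to \eqref{eq:A}, we obtain
\begin{equation}\label{eq:frob}
\chi\in\cW\text{ and }\xi_i\cdot\chi=\xi_i(h)\chi\text{ for all }i
\iff
\chi^f\in\cW\text{ and }\xi_i\cdot\chi^f=\chi^{\xi_if}\text{ for all }i,f.
\end{equation}

\begin{proposition}\label{p:etale}
Let $x\in X_U$.
\begin{enumerate}
\item We have $x=x_h$ for a semisimple $h\in\fg$, and $h$ is unique up to $G$-conjugacy.
\item Every $x$-continuous linear map from $U$ to a vector space extends uniquely to an $x_h$-continuous linear map on $V^{G_h}$.
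\end{enumerate}
\end{proposition}
\begin{proof}
Since $U/F^eU$ is finite dimensional, it suffices to prove (2) for functionals.

Let $h$ be semisimple. The automorphism $e^{h_1}$ of $V^{G_h}$ carries the filtration for $x_h$ to the filtration for $x_0$. By Lemma \ref{l:fg} for $G_h$, the $x_h$-continuous functionals on $V^{G_h}$ are therefore the functionals
\begin{equation}\label{eq:chi}
\chi=\phi\circ e^{h_1},\qquad\phi\in(V')^{G_h}.
\end{equation}
Their restrictions to $U$ are $x_h$-continuous. The correlation functions of $\phi$ are rational. So by \eqref{eq:eh}, $\chi$ satisfies the left side of \eqref{eq:frob}. Hence $\chi^f=f\cdot\chi^1$, where $\chi^1$ is the invariant extension of $\chi|_U$.

It follows that $\chi|_U$ determines $\chi$. If $\chi\neq0$, then $\chi|_U$ also determines $O$, as the support of $\C[\fg]\cdot\chi^1$. This proves both uniqueness assertions.

For existence, let $\psi$ be an $x$-continuous functional on $U$, extended invariantly to $V$. It remains $x$-continuous, so $\psi\in\cW$. Apply Lemma \ref{l:uniform} to a faithful module $R$. The operator $\prod_{\lambda\in\Lambda}(D_1-\lambda)$ kills $\psi(c(s_1)\Xi)$ for all $c\in V[R]$ and all $\Xi$. By \eqref{eq:A} and cancellation, $\psi$ is annihilated by the ideal of the subscheme
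\[
Z=\Big\{h\in\fg\ \Big|\ \prod_{\lambda\in\Lambda}(h|_R+\lambda)=0\Big\}.
\]
The points of $Z$ form finitely many semisimple orbits. The tangent space of $Z$ at $h$ is $\fg\cap[h,\End R]=[h,\fg]$. So $Z$ is reduced, and it is the disjoint union of these orbits.

Let $O\subset Z$ be one of the orbits and $h\in O$. We regard $\C[O]$ as a direct factor of $\C[Z]$. There is a $G_h$-invariant $\chi$ such that $f\cdot\psi=\chi^f$ for all $f\in\C[O]$. By \eqref{eq:frob}, $\chi\in\cW$ and $\xi_i\cdot\chi=\xi_i(h)\chi$. We show that $\chi$ has the form \eqref{eq:chi}.

Fix $c\in V$. By Lemma \ref{l:uniform} there is $d$ such that, for all $v$, the rational coefficients of the exponentials in $\psi(Y(c,s_1)v)$ have degree at most $d$. The same bound on the degree in $s_1$ holds for each summand of each correlation function $\psi(c(s_1)\Xi)$. Indeed, for $j>d$ the coefficient of $e^{\lambda s_1}s_1^j$ in the expansion at $s_1=\infty$ is an element of $\cE_{m-1}$ whose expansion at the origin vanishes. By \eqref{eq:beta}, the bound passes from $\psi$ to $\xi_i\cdot\psi$, and so to all $f\cdot\psi$. It then passes to $\chi$, since each correlation function of $\chi$ is one of some $\chi^f$.

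Now suppose $h_0c=\lambda c$. By \eqref{eq:A}, only the exponential $e^{\lambda s}$ occurs in $\chi(Y(c,s)v)$. Put $\phi=\chi\circ e^{-h_1}$. Then \eqref{eq:eh} gives
\[
\phi(Y(c,s)v)=e^{-\lambda s}\chi\big(Y(e^{-h_1}c,s)e^{-h_1}v\big)\in s^{d'}\C[s^{-1}],
\]
with $d'$ independent of $v$. So for every $c\in V$, the functional $\phi$ kills $c_{-j}V$ for all large $j$. In a monomial \eqref{eq:GN} of large weight, $j_1$ is large. Hence $\phi\in V'$, as claimed.

Summing over the orbits in $Z$, we have written $\psi|_U$ as a sum of restrictions of functionals \eqref{eq:chi}. Functionals continuous at distinct points are linearly independent, so the terms with $x_h\neq x$ vanish. Taking $\psi=x$ proves the existence in (1). Taking $\psi$ arbitrary proves the existence in (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variety}]
Finite generation is Lemma \ref{l:fg}. For $u\in U_n$, the function $h\mapsto x_h(u)$ is an invariant homogeneous polynomial of degree $n$. So we have a graded homomorphism $R_U\to\C[\fg]^G$. The induced morphism is bijective by Proposition \ref{p:etale}(1). It is finite because the preimage of the vertex is the vertex.
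\end{proof}

\section{Irreducible weak modules for $V^G$}\label{s:weak}

All fields $k$ in this section are algebraically closed and of finite transcendence degree over $\C$. Such a field is abstractly isomorphic to $\C$, so the results above apply over it.

Let $(q,g)$ be a twisting datum over $k$. We put $H=G_q$ and $U=V_k^H$, and we let $N$ be a weak $g$-twisted $U$-module. Fix $r\in\Q_{\ge0}$, and let $D$ be a positive multiple of the denominator of $r$ and of the order of $g$ on $U$.

For a homogeneous $g$-eigenvector $a\in U$, the \emph{excess} of the mode $a_l$ is $(r+1)\wt a-1-l\in\frac1D\Z$. Let $o(a)$ be the mode of excess $0$, with $o(a)=0$ if there is no such mode, and extend $o$ linearly. Let $\Omega_r(N)$ be the space of vectors killed by all modes of negative excess. For $r=0$ this is the usual space of lowest weight vectors.

By the commutator formula, the commutator of two modes is a combination of modes whose excess is at most the sum of the two excesses minus $r$. Hence a product of modes of negative total excess kills $\Omega_r(N)$. Suppose that $N$ is generated by a subspace $N^0\subset\Omega_r(N)$. Let $N_e$ be the span of the images of $N^0$ under the products of total excess at most $e$. This is an exhaustive filtration, indexed by $\frac1D\Z$, with $N_e=0$ for $e<0$.

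For $m\in N$ we define
\[
\Psi_m:U\to N(\!(w^{1/D})\!),\qquad\Psi_m(v)=w^{(r+1)\wt v}\,Y_N(v,w)m\quad(v\text{ homogeneous}).
\]
Then $m\in\Omega_r(N)$ if and only if $\Psi_m(U)\subset N[[w^{1/D}]]$. In that case the constant term of $\Psi_m(v)$ is $o(v)m$. Put $\epsilon=(r+1)\wt a-l$. The identity \eqref{eq:jacobi} becomes
\begin{multline}\label{eq:J}
\sum_{i\ge0}\binom liw^{ri}\Psi_m(a_{n+i}v)\\
=w^{\epsilon-(r+1)(n+1)}\sum_{i\ge0}(-1)^i\binom ni\Big(w^ia_{l+n-i}\Psi_m(v)-(-1)^nw^{n-i}\Psi_{a_{l+i}m}(v)\Big).
\end{multline}
This holds for all $v\in U$, homogeneous or not.

\begin{lemma}\label{l:top}
\begin{enumerate}
\item If $m$ is killed by the modes of negative excess of a set of homogeneous $g$-eigenvectors that strongly generates $U$, then $m\in\Omega_r(N)$.
\item If $r>0$, then $a\mapsto o(a)$ makes $\Omega_r(N)$ an $R_U$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the modes of $a$ of negative excess kill $m$. In \eqref{eq:J}, take $n=-j<0$ and choose $l$ so that $0\le\epsilon<1$. Then $a_{l+i}m=0$ for all $i\ge0$, and so
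\[
\sum_{i\ge0}\binom liw^{ri}\Psi_m(a_{i-j}v)=w^{(r+1)(j-1)+\epsilon}\big(a_{l-j}+O(w)\big)\Psi_m(v).
\]
Induction on the weight gives (1). For (2), the operators $o(a)$ preserve $\Omega_r(N)$ by the commutator formula. The constant term of the last equation gives $o(a_{-1}v)m=o(a)o(v)m$, and $o(a_{-j}v)m=0$ for $j\ge2$.
\end{proof}

For $r>0$, we call $0\neq m\in\Omega_r(N)$ an \emph{eigenvector of type $x\in X_U$} if $o(a)m=x(a)m$ for all $a\in U$.

\begin{lemma}\label{l:scalar}
Let $r>0$ and suppose that $N$ is generated by $\Omega_r(N)$. Then $N$ has a well-ordered ascending filtration by submodules in which each factor is a subquotient of a module of the following kind. It is a weak $g$-twisted $U\otimes_kk'$-module, for some extension $k'$ of $k$, and it is generated by an eigenvector.
\end{lemma}
\begin{proof}
It suffices to find a non-zero submodule with the stated property in each non-zero quotient $N'$ of $N$. The algebra $R_U$ is Noetherian. Choose $0\ne m\in\Omega_r(N')$ whose annihilator $\mathfrak p\subset R_U$ is maximal among the annihilators of such vectors. Then $B=R_U/\mathfrak p$ is a domain.

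In the product $\prod_{f\in B}N'$, let $P$ be the span of the images of $p^0=(fm)_{f\in B}$ under all products of modes. Every component of $p^0$ lies in $\Omega_r(N')$, so $P$ is a weak $g$-twisted module. The component at $f=1$ maps $P$ onto the submodule generated by $m$. The formula $(pb)_f=p_{fb}$ defines an action of $B$ on $P$ by module endomorphisms, and $p^0a=o(a)p^0$. For the filtration $P_e$ generated by $p^0B$, we therefore have
\[
o(a)p-pa\in P_{e-r}\qquad(p\in P_e,\ a\in U).
\]

We claim that $P$ is torsion free over $B$. If not, take a non-zero torsion element $p\in P_e$ with $e$ minimal. The torsion elements form a submodule. So minimality gives $p\in\Omega_r(P)$ and $o(a)p=pa$ for all $a$. A non-zero component of $p$ is then a vector in $\Omega_r(N')$ whose annihilator strictly contains $\mathfrak p$. This is a contradiction.

Hence $P$ embeds in $P\otimes_Bk'$, where $k'$ is the algebraic closure of the fraction field of $B$. This module is generated by the eigenvector $p^0$.
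\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l:extend}
Let $r>0$ and suppose that $N$ is generated by an eigenvector $m$ of type $x$. Write $x=x_h$ with $h$ a semisimple element of the Lie algebra of $H$, and put $\tilde U=V_k^{H_h}$ and $\zeta=e^{-2\pi\sqrt{-1}\,r}$. Then there is $\tilde g\in gH$ with $\tilde gh=\zeta h$, and the action of $U$ on $N$ extends to a weak $\tilde g$-twisted $\tilde U$-module structure. For this structure, $m$ is an eigenvector of type $x_h$.
\end{lemma}
\begin{proof}
\emph{Step 1: the coefficients of $\Psi_m$ are $x$-continuous.}
In \eqref{eq:J}, take $n=-j<0$ and choose $l$ so that $0<\epsilon\le1$. Then $a_lm=x(a)m$ and $a_{l+i}m=0$ for $i\ge1$. Also $x(a)=0$ unless $\epsilon=1$. Therefore
\begin{equation}\label{eq:cont}
\Psi_m(a_{-j}v)+(-1)^jw^{r(j-1)}x(a)\Psi_m(v)
=w^{(r+1)(j-1)+\epsilon}A(w)\Psi_m(v)-\sum_{i\ge1}\binom liw^{ri}\Psi_m(a_{i-j}v),
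\end{equation}
with $A(w)\in(\End N)[[w]]$.

Put $\eta=1/(2D)$. We show by induction on $e'\ge0$ that, for all $e$, the order in $w$ of $\Psi_m(F^eU)$ is at least $\eta\min(e,e')$. The case $e'=0$ is clear. For $e>0$, the space $F^eU$ is spanned by the vectors $(a_{-1}-x(a))v$ with $v\in F^{e-1}U$, and the vectors $a_{-j}v$ with $j\ge2$ and $v\in F^{e-j}U$. For $v\in F^{e-j}U$ and $j\geq1$ we have $a_{i-j}v\in F^{e-i-1}U$, by \eqref{eq:filt}. The exponents in \eqref{eq:cont} satisfy
\[
ri\ge(i+1)\eta\quad(i\ge1),\qquad r(j-1)\ge j\eta\quad(j\ge2),\qquad(r+1)(j-1)+\epsilon\ge j\eta\quad(j\geq1).
\]
So \eqref{eq:cont} gives the bound for $e'+1$. Hence each coefficient of $\Psi_m$ is $x$-continuous.

The case $n=0$ of \eqref{eq:J} expresses $\Psi_{a_lm'}$ in terms of $\Psi_{m'}$. Since $r>0$, it follows that for every $m'\in N$ the series $\Psi_{m'}(v)$ has order bounded below uniformly in $v$, and has $x$-continuous coefficients.

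By Proposition \ref{p:etale}(2), these coefficients extend uniquely to $x_h$-continuous maps $\tilde U\to N$. For homogeneous $v\in\tilde U$ we define $Y_N(v,w)m'=w^{-(r+1)\wt v}\Psi_{m'}(v)$. By uniqueness, this is linear in $m'$, we have $\Psi_m(\tilde U)\subset N[[w^{1/D}]]$, and the constant term of $\Psi_m(v)$ is $x_h(v)m$. We shall use repeatedly that an identity between $x_h$-continuous maps holds on $\tilde U$ as soon as it holds on $U$.

\emph{Step 2: the monodromy.}
Let $\sigma$ be the substitution $w^\alpha\mapsto e^{-2\pi\sqrt{-1}\,\alpha}w^\alpha$. The fact that $N$ is $g$-twisted means
\begin{equation}\label{eq:mono}
\sigma\Psi_{m'}(v)=\Psi_{m'}(\zeta^{\omega_1}gv)\qquad(v\in U).
\end{equation}
For $m'=m$, the constant term gives $x_h=x_h\circ\zeta^{\omega_1}g=x_{\zeta g^{-1}h}$ on $U$. By Proposition \ref{p:etale}(1), $\zeta g^{-1}h$ is $H$-conjugate to $h$. This gives $\tilde g\in gH$ with $\tilde gh=\zeta h$.

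The operator $\zeta^{\omega_1}\tilde g$ preserves $\tilde U$ and $x_h$, and so it preserves each $F^e\tilde U$. It agrees with $\zeta^{\omega_1}g$ on $U$. Hence \eqref{eq:mono} holds on $\tilde U$ with $\tilde g$ in place of $g$.

\emph{Step 3: the Jacobi identity.}
The derivative property reads
\[
\Psi_{m'}(\omega_0v)=w^r\big(w\partial_w\Psi_{m'}(v)-(r+1)\Psi_{m'}(\omega_1v)\big).
\]
It extends to $\tilde U$ by \eqref{eq:filt}. Now fix $a\in U$. Each coefficient of $w$ in \eqref{eq:J} is a finite sum of $x_h$-continuous functions of $v$. So the twisted Jacobi identity holds for the pairs $(a,v)$ with $a\in U$ and $v\in\tilde U$.

By skew-symmetry and the derivative property, it then holds for the pairs $(a,v)$ with $a\in\tilde U$ and $v\in U$ (cf. \cite{L1}). Fix a homogeneous $\tilde g$-eigenvector $a\in\tilde U$. By \eqref{eq:filt} for $\tilde U$, the coefficients of \eqref{eq:J} are again $x_h$-continuous in $v$. So \eqref{eq:J} holds for all $v\in\tilde U$.
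\end{proof}

We also need the effect of a twist on eigenvectors. Let $h$ be a semisimple element of the Lie algebra of $H$ that is fixed by $H$ and satisfies $gh=e^{-2\pi\sqrt{-1}\,r}h$. Twisting $N$ by $-hz^{-r}/r$ replaces $\Psi_m(v)$ by
\[
\Psi_m\Big(\exp\Big(-\frac1r\sum_{j\ge1}\binom{-r}jw^{r(j-1)}h_j\Big)v\Big)=\Psi_m\big((e^{h_1}+O(w^r))v\big).
\]
Therefore
\begin{equation}\label{eq:type}
\text{an eigenvector of type $x$ becomes an eigenvector of type $x\circ e^{h_1}$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We consider collections $(k,q,g,N,r)$ with the following properties:
\begin{enumerate}
\item $(q,g)$ is a twisting datum over $k$, and all its exponents $r_i$ exceed $r\in\Q_{\ge0}$;
\item $N$ is a weak $g$-twisted $V_k^{G_q}$-module generated by $\Omega_r(N)$;
\item $M$ is a subquotient of $N^q$ as a complex $V^G$-module.
\end{enumerate}
By Lemmas \ref{l:fg} and \ref{l:top}(1), the collection $(\C,0,1,M,r)$ has these properties for large $r$.

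Suppose that we have such a collection with $r>0$. Since $M$ is irreducible, it is a subquotient of the twist by $q$ of one of the factors in Lemma \ref{l:scalar}. After extending $k$, we may thus assume that $N$ is generated by an eigenvector $m$ of type $x_h$.

Extend $N$ to a $\tilde g$-twisted $\tilde U$-module by Lemma \ref{l:extend}. Put
\[
\tilde q=q-hz^{-r}/r,\qquad\tilde N=N^{hz^{-r}/r}.
\]
The group $H$ fixes the coefficients of $q$. Hence $(\tilde q,\tilde g)$ is a twisting datum, with $G_{\tilde q}=H_h$. The modes that occur in $\Delta_q$ and $\Delta_{\tilde q}$ commute, so $\tilde N^{\tilde q}=N^q$ as $V^G$-modules.

By \eqref{eq:type}, $m$ has type $x_0$ in $\tilde N$. So $m$ is killed by all modes of excess at most $0$ of vectors of positive weight. Choose finitely many homogeneous $\tilde g$-eigenvectors of positive weight that strongly generate $\tilde U$. Let $T$ be the order of $\tilde g$ on $\tilde U$. Let $\tilde r$ be the largest number less than $r$ in the set
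\[
\{\,n/(T\wt a)\mid n\in\N,\ a\text{ one of the generators}\,\}.
\]
Then $m\in\Omega_{\tilde r}(\tilde N)$ by Lemma \ref{l:top}(1). Thus $(k,\tilde q,\tilde g,\tilde N,\tilde r)$ again has properties (1)--(3).

We repeat this step. The group $G_q$ can decrease only finitely many times. As long as it does not decrease, we may keep $g$ and the generators fixed, and then $r$ decreases strictly within a fixed discrete set. So we reach $r=0$ after finitely many steps.

For $r=0$, the excess of $a_l$ is $\wt a-l-1$. The direct sum $\bigoplus_eN_e$ of the terms of the filtration is then a $\frac1T\N$-graded weak $g$-twisted module, and it maps onto $N$. Replacing $N$ by this module completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $0\neq h\in\fg$ be semisimple and $r=1$. Twist the $V^{G_h}$-module $V$ by $-hz^{-1}$. By \eqref{eq:type}, the vacuum becomes an eigenvector of type $x_h$. Let $M_h$ be an irreducible quotient of the $V^G$-submodule that it generates.

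For $a\in V^G$, the operator $o(a)-x_h(a)$ lowers the filtration of $M_h$, so it is locally nilpotent. Hence $M_h$ determines $x_h$. By Theorem \ref{thm:variety}, it determines the conjugacy class of $h$, and there are uncountably many classes. On an $\N$-graded module, $o(a)$ is locally nilpotent whenever $\wt a>0$. Since $x_h\neq x_0$, the module $M_h$ admits no $\N$-grading.
\end{proof}

\section*{Notation}

\begin{tabular}{lp{12cm}}
$V[R]$ & $(V\otimes R)^G$ for a finite dimensional $G$-module $R$.\\
$R_U$, $X_U$ & $U/C_2(U)$ and its variety of characters.\\
$x_h$ & the coefficient of $\vac$ in $e^{h_1}(\cdot)$.\\
$G_h$, $G_q$ & the centralizers of $h$ and of the coefficients of $q$.\\
$N^q$ & the twist \eqref{eq:twist} of $N$.\\
$F^eW$ & the filtration attached to a point $x\in X_U$ (Section \ref{s:pre}).\\
$\cE_m$, $D_i$ & exponential-rational functions and the operators that read off their exponents.\\
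$\Omega_r(N)$, $o(a)$ & the vectors killed by the modes of negative excess, and the mode of excess $0$.\\
$\Psi_m(v)$ & $w^{(r+1)\wt v}Y_N(v,w)m$.
\end{tabular}

\end{document}
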